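\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\Kbar}{\overline K}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{A uniform $\ell$-adic Chebotarev theorem and the least ordinary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

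\begin{abstract}
Serre bounded the number of primes whose Frobenius, in an $\ell$-adic Galois representation, lies on a given subvariety. His constants depend in an unspecified way on the image of the representation. We prove bounds with the same exponents in which the constants are independent of the image, and the ramification enters explicitly through the product $N$ of the ramified primes. As an application, every abelian surface and every K3 surface over a number field has a prime of ordinary reduction of norm at most $N^c$, or at most $c(\log N)^2$ under GRH, where $c$ depends only on the degree of the field. We obtain bounds of the same shape for the least prime with maximal Frobenius torus of any smooth projective variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, let $\ell$ be a prime, and let
\[
\rho\colon \Gal_K:=\Gal(\Kbar/K)\to \GL_n(\QQ_\ell)
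\]
be a continuous representation that is ramified at only finitely many primes. Fix a squarefree positive integer $N$, divisible by $\ell$, such that both $K/\QQ$ and $\rho$ are unramified away from $N$. The image $\Gamma:=\rho(\Gal_K)$ is a compact $\ell$-adic Lie group, and each prime $\p\nmid N$ of $K$ determines a conjugacy class $\rho(\Frob_\p)$ in it.

When $\rho$ comes from the cohomology of a variety, many degenerate properties of the reduction modulo $\p$ force $\rho(\Frob_\p)$ to satisfy a polynomial equation.

\begin{definition}
Let $e\geq 1$ be an integer. An \textsf{algebraic condition of degree $e$} is a subset $Z\subseteq\Gamma$, stable under conjugation by $\Gamma$, that is the common zero set in $\Gamma$ of some polynomials over $\QQ_\ell$ of degree at most $e$ in the matrix entries.
\end{definition}

We ask how soon one meets a prime whose Frobenius lies outside $Z$, and how soon such primes reach their expected proportion. For finite $\Gamma$, the effective Chebotarev theorem answers both questions. For infinite $\Gamma$, the usual procedure is to reduce modulo $\ell^k$. The size of $k$ then depends on how close $\Gamma$ comes to lying in $Z$, which is hard to control without an effective open image theorem. We will show that both questions can be answered with no such information.

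\subsection{Some quantities}

Write $d$ for the dimension of $\Gamma$. Let $G$ be the Zariski closure of $\Gamma$ in $\GL_{n,\QQ_\ell}$, let $G^\circ$ be its identity component, and put $\Gamma^\circ:=\Gamma\cap G^\circ(\QQ_\ell)$. We call the cosets of $\Gamma^\circ$ the \textsf{components} of $\Gamma$.

Let $Z$ be an algebraic condition. Denote by $\delta(Z)$ the proportion of components that are contained in $Z$, and by $Z'$ what remains of $Z$ once these components are removed. Let $\dim Z'$ be the largest dimension of an $\ell$-adic submanifold contained in $Z'$; it is less than $d$. Put
\[
\beta(Z):=(d-\dim Z')/d\geq 1/d,
\]
with the convention that $\beta(Z)=1$ if $Z'$ is empty.

For a subset $C\subseteq \Gamma$ that is stable under conjugation, let $\pi_C(x)$ be the number of primes $\p\nmid N$ of $K$ with $\Nm\p\leq x$ and $\rho(\Frob_\p)\subseteq C$. Our error terms involve the functions
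\[
E(x):=\frac{\log N+\log\log x}{\log x}\qquad\text{and}\qquad E_{\mathrm{GRH}}(x):=\frac{\log x\cdot\log(Nx)}{x^{1/2}}\qquad (x\geq 3).
\]
By GRH we mean the Riemann hypothesis for Dedekind zeta functions.

\subsection{Main results}

Our first theorem counts the primes that satisfy an algebraic condition.

\begin{thm}\label{T:count}
Let $Z$ be an algebraic condition of degree $e$, and take any $0<\beta\leq\beta(Z)$. The following hold for all $x\geq 3$, with implied constants depending only on $n$, $\ell$, $e$ and $[K:\QQ]$.
\begin{enumerate}
\item[(a)] We have $\pi_{Z'}(x)\ll E(x)^{\beta}\, x/\log x$.
\item[(b)] Under GRH, we have $\pi_{Z'}(x)\ll E_{\mathrm{GRH}}(x)^{\beta}\, x/\log x$ and
\[
\pi_Z(x)=\delta(Z)\Li(x)+O\big(E_{\mathrm{GRH}}(x)^{\beta}\, x/\log x\big).
\]
\end{enumerate}
If $\beta\leq 1/d$, the implied constants can be taken to be $O_{n,\ell,[K:\QQ]}(e^{n^2})$.
\end{thm}

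\begin{remark}
The exponent $\beta(Z)$ is that of Serre \cite[Th\'eor\`eme~10]{Ser81}, and we follow his way of passing from finite quotients to $\Gamma$. His constants depend on the pair $(\Gamma,Z)$. What is new here is the uniformity in this pair. In particular, the error term in (b) is already small when $x$ is a large multiple of $(\log N)^{2+\varepsilon}$. We do not assume that $\rho$ is semisimple, geometric, or part of a compatible system.
\end{remark}

The second theorem is the corresponding analogue of Linnik's theorem.

\begin{thm}\label{T:least}
There are positive constants $c$ and $\kappa$, depending only on $n$, $\ell$ and $[K:\QQ]$, with the following property. Let $Z$ be an algebraic condition of degree $e$, and let $\Omega$ be a component of $\Gamma$ not contained in $Z$. Then there is a prime $\p\nmid N$ of degree one such that $\rho(\Frob_\p)$ meets $\Omega-Z$ and
\[
\Nm\p\leq N^{c\,e^{\kappa}}.
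\]
Under GRH, there is such a prime with $\Nm\p\leq c\,e^{\kappa}(\log N)^2$.
\end{thm}

\begin{remark}
For the condition that two traces agree, bounds of this kind go back to Serre \cite[\S8]{Ser81} and to the lemma of Faltings \cite[proof of Satz~5]{Fal83} behind the Faltings--Serre method. For fixed $e$, one can also obtain Theorem~\ref{T:least} by applying that lemma to tensor powers of $\rho$. This gives constants that are exponential in a power of $e$, and it does not give Theorem~\ref{T:count}.
\end{remark}

We now turn to geometry, where we always take $\ell=2$. Let $X$ be a smooth projective variety over $K$. Let $N$ be an even squarefree positive integer, divisible by the primes ramified in $K$, such that $X$ has a smooth projective model over $\OO_K[1/N]$.

\begin{thm}\label{T:ordinary}
Let $X$ be an abelian surface or a K3 surface, and put $\beta=1/10$ or $\beta=1/210$, respectively. The following hold with constants depending only on $[K:\QQ]$.
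\begin{enumerate}
\item[(a)] The surface $X$ has ordinary reduction at some prime $\p\nmid N$ with $\Nm\p\leq N^c$. Under GRH, there is such a prime with $\Nm\p\leq c(\log N)^2$.
\item[(b)] Under GRH, the number of primes $\p\nmid N$ of ordinary reduction with $\Nm\p\leq x$ is
\[
\delta_X\Li(x)+O\big(E_{\mathrm{GRH}}(x)^{\beta}\,x/\log x\big),
\]
where $\delta_X>0$ is the density of these primes.
\end{enumerate}
\end{thm}

\begin{remark}
That $\delta_X$ is positive is due to Ogus \cite{Ogu} for abelian surfaces, and to Joshi--Rajan \cite{JR} and Bogomolov--Zarhin \cite{BZ} for K3 surfaces. We use their observation that non-ordinary reduction is an algebraic condition. Sawin \cite{Saw} computed $\delta_X$ for abelian surfaces. We know of no earlier bound in terms of $N$ and $[K:\QQ]$ alone for the least ordinary prime of all these surfaces.

No bound can be smaller than a constant multiple of $\log N$. Indeed, given $y\geq 2$, choose a supersingular Weierstrass equation over $\FF_p$ for each $p\leq y$. The Chinese remainder theorem lifts these to an elliptic curve over $\QQ$ with $\log N\ll y$, whose square has no ordinary prime up to $y$.
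\end{remark}

Now let $X$ be arbitrary, and fix $i\geq 1$ such that the $i$-th Betti number $b$ of $X$ is non-zero. Let $\rho$ be the dual of $H^i(X_{\Kbar},\QQ_2)$, and let $r$ be the dimension of a maximal torus of $G^\circ$. By Deligne \cite{Del}, for $\p\nmid N$ the characteristic polynomial of $\rho(\Frob_\p)$ has integer coefficients, and its complex roots have absolute value $(\Nm\p)^{i/2}$. These roots generate a subgroup $\Phi_\p$ of $\CC^\times$. We say that $\p$ has \textsf{maximal Frobenius torus} if $\rho(\Frob_\p)\subseteq\Gamma^\circ$ and $\Phi_\p\cong\ZZ^r$.

\begin{thm}\label{T:torus}
The following hold with constants depending only on $b$, $i$ and $[K:\QQ]$.
\begin{enumerate}
\item[(a)] Some prime $\p\nmid N$ with $\Nm\p\leq N^c$ has maximal Frobenius torus. Under GRH, there is such a prime with $\Nm\p\leq c(\log N)^2$.
\item[(b)] Among the primes $\p\nmid N$ with $\Nm\p\leq x$ and $\rho(\Frob_\p)\subseteq\Gamma^\circ$, all but $O(E(x)^{1/b^2}x/\log x)$ have maximal Frobenius torus. Under GRH, one can replace $E$ by $E_{\mathrm{GRH}}$.
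\end{enumerate}
\end{thm}

\begin{remark}
Frobenius tori were introduced by Serre \cite{SerIV}. For an abelian variety and $i=1$, Zywina \cite[\S7]{Zyw} showed under GRH that the least such norm is bounded by a power of $\max\{[K:\QQ],h,\log N\}$, where $h$ is the Faltings height. He obtained no unconditional bound. Theorem~\ref{T:torus} removes the height, gives the exponent $2$ under GRH, and has an unconditional form. We do not track the dependence on $[K:\QQ]$.
\end{remark}

\begin{cor}\label{C:reductions}
In each of the following cases there is a prime $\p\nmid N$ with the stated property and $\Nm\p\leq N^c$. Under GRH, there is one with $\Nm\p\leq c(\log N)^2$.
\begin{enumerate}
\item[(a)] Let $X$ be a K3 surface. The reduction at $\p$ is ordinary, and its geometric Picard number is the smallest that occurs at any prime not dividing $N$. Here $c$ depends only on $[K:\QQ]$.
\item[(b)] Let $X$ be an abelian variety of dimension $g$ for which $\End(X_{\Kbar})\otimes\QQ$ is a totally real field of degree $g$. The reduction at $\p$ is absolutely simple. Here $c$ depends only on $g$ and $[K:\QQ]$.
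\end{enumerate}
\end{cor}

Charles \cite{Cha} described the generic Picard number of the reductions of a K3 surface in terms of its Hodge structure. Part (a) bounds the search for a prime at which it is attained.

\begin{remark}
Our method treats algebraic conditions only. It does not bound the least prime of simple reduction of a general abelian variety, and it says nothing about the existence of ordinary primes for abelian varieties of dimension at least $3$.
\end{remark}

\subsection{Notation}

Subscripts on $\ll$ and $O$ list the quantities on which the implied constant may depend. For a number field $L$, we put $n_L:=[L:\QQ]$ and write $D_L$ for the absolute value of its discriminant. The absolute value on $\overline\QQ_\ell$ satisfies $|\ell|=1/\ell$. We write $\QQ_\ell\langle t_1,\dots,t_d\rangle$ for the ring of power series whose coefficients tend to $0$. It is a domain, and its elements are determined by their values on $\ZZ_\ell^d$.

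\subsection{Overview}

Section~\ref{S:background} collects the facts we need about finite Galois extensions. The main step is in \S\ref{S:groups}. There we replace the congruence filtration of $\Gamma$ by the power filtration of a uniform subgroup of bounded index. In the associated coordinates, a polynomial becomes a power series whose Weierstrass degree is bounded independently of $\Gamma$. We deduce Theorems~\ref{T:count} and~\ref{T:least} in \S\ref{S:main}. Theorem~\ref{T:ordinary}, Theorem~\ref{T:torus} and Corollary~\ref{C:reductions} are proved in \S\ref{S:ordinary}, \S\ref{S:torus} and \S\ref{S:cor}.

\section{Background: finite Galois extensions}\label{S:background}

The discriminant estimates of \cite[\S1, Propositions~5 and~6]{Ser81} give the following.

\begin{lemma}\label{L:disc}
Let $L/K$ be a finite Galois extension. If $L/\QQ$ is unramified away from an integer $N\geq 2$, then $\log D_L\ll_{[K:\QQ]} n_L(\log N+\log n_L)$.
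\end{lemma}

The first assertion of the next theorem is \cite[Theorem~1.1]{LMO}. The second follows from \cite[Theorem~5.1]{BS} and Minkowski's bound $n_M\ll\log D_M$.

\begin{thm}\label{T:finite least}
There is an absolute constant $c_1$ with the following property. Let $M\neq\QQ$ be a finite Galois extension of $\QQ$, and let $\sigma\in\Gal(M/\QQ)$. Then there is a prime $p\leq D_M^{c_1}$, unramified in $M$, whose Frobenius class contains $\sigma$. Under GRH, there is such a prime with $p\leq c_1(\log D_M)^2$.
\end{thm}

Let $L/K$ be a finite Galois extension with group $H$, and let $C\subseteq H$ be stable under conjugation. Write $\pi_C(x,L/K)$ for the number of primes of $K$ of norm at most $x$ that are unramified in $L$ and have Frobenius in $C$.

\begin{thm}\label{T:finite count}
The following hold with absolute constants.
\begin{enumerate}
\item[(i)] {\rm(Thorner--Zaman \cite[Theorem~1.1]{TZ})} If $x\geq (2D_L n_L^{n_L})^{c_2}$, then
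\[
\pi_C(x,L/K)\ll \frac{|C|}{|H|}\cdot\frac{x}{\log x}.
\]
\item[(ii)] {\rm(Lagarias--Odlyzko, in the form \cite[Th\'eor\`eme~4]{Ser81})} Under GRH, for all $x\geq 3$,
\[
\pi_C(x,L/K)=\frac{|C|}{|H|}\Big(\Li(x)+O\big(x^{1/2}(\log D_L+n_L\log x)\big)\Big).
\]
\end{enumerate}
\end{thm}

\section{Some $\ell$-adic group theory}\label{S:groups}

In this section, $\Gamma$ is any closed subgroup of $\GL_n(\ZZ_\ell)$. We keep the notation $d$, $G$, $\Gamma^\circ$ and $Z'$ from the introduction. Let
\[
m:=\binom{n^2+e}{n^2}
\]
be the dimension of the space of polynomials of degree at most $e$ in the matrix entries.

\begin{prop}\label{P:key}
There are open normal subgroups $\Gamma^\circ\supseteq U_0\supseteq U_1\supseteq\cdots$ of $\Gamma$ such that the following hold for all $k\geq 0$.
\begin{enumerate}
\item[(i)] We have $[\Gamma:U_0]\ll_{n,\ell}1$ and $[U_0:U_k]=\ell^{kd}$.
\item[(ii)] Let $Z$ be an algebraic condition of degree $e$, and let $g$ lie in a component that is not contained in $Z$. Then $Z$ meets at most $2dm\,\ell^{k(d-1)}$ of the cosets of $U_k$ in $gU_0$.
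\item[(iii)] In the situation of {\rm(ii)}, if $Z'$ is non-empty, then the number of these cosets that meet $Z$ is $O_{n,\ell,e}(\ell^{k\dim Z'})$.
\end{enumerate}
\end{prop}

If $d=0$, then $\Gamma^\circ=1$ and we take $U_k=1$. We therefore assume that $d\geq 1$.

\subsection{Coordinates}

\begin{lemma}\label{L:uniform}
The group $\Gamma$ has an open normal subgroup $U\subseteq 1+\ell^2M_n(\ZZ_\ell)$ of index $O_{n,\ell}(1)$, and there are elements $u_1,\dots,u_d\in U$, such that the following hold.
\begin{enumerate}
\item[(i)] The map $u\colon\ZZ_\ell^d\to U$, $t\mapsto u_1^{t_1}\cdots u_d^{t_d}$, is an isomorphism of $\ell$-adic manifolds.
\item[(ii)] The $\ell^k$-th powers in $U$ form an open normal subgroup $U_k$ of $\Gamma$, and $u$ induces a bijection $(\ZZ/\ell^k\ZZ)^d\to U/U_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the theory of powerful groups from \cite{DDMS}. The pro-$\ell$ group $1+\ell^2M_n(\ZZ_\ell)$ is torsion-free and has rank at most $n^2$ \cite[\S5.1]{DDMS}. The same is then true of its intersection $\Gamma_1$ with $\Gamma$, which is normal in $\Gamma$ of index at most $\ell^{2n^2}$.

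A pro-$\ell$ group of finite rank has an open characteristic powerful subgroup whose index is bounded in terms of $\ell$ and the rank \cite[Theorem~3.10]{DDMS}. Let $U$ be such a subgroup of $\Gamma_1$. Being finitely generated, powerful and torsion-free, it is uniform \cite[Theorem~4.5]{DDMS}. Part (i) holds for any minimal set of topological generators of a uniform group \cite[Theorem~4.9 and Chapter~8]{DDMS}.

The set $U_k$ is a term of the lower $\ell$-series of $U$ \cite[Theorem~3.6]{DDMS}, so it is a characteristic subgroup of index $\ell^{kd}$. Since it is normal and contains each $u_i^{\ell^k}$, the map $u$ induces a surjection $(\ZZ/\ell^k\ZZ)^d\to U/U_k$. The two sets have the same size.
\end{proof}

\subsection{Weierstrass degrees}

For non-zero $F\in\QQ_\ell\langle t_1,\dots,t_d\rangle$, let $w(F)$ be the largest total degree of a monomial whose coefficient in $F$ has maximal absolute value. If $F$ is scaled so that this absolute value is $1$, then $w(F)$ is the degree of the polynomial $F \bmod \ell$.

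The next lemma is the source of our uniformity. It holds however small $f$ may be on the coset.

\begin{lemma}\label{L:degree}
Let $f$ be a polynomial of degree at most $e$ in the matrix entries, and let $g\in\Gamma$. The function $F(t):=f(g\,u(t))$ is given by an element of $\QQ_\ell\langle t_1,\dots,t_d\rangle$. If $F\neq 0$, then $w(F)\leq 2dm$.
\end{lemma}

\begin{proof}
Let $V$ be the space of functions $gU\to\QQ_\ell$ given by polynomials of degree at most $e$, with the supremum norm. It has dimension at most $m$. We may assume that $f$ has norm $1$ in $V$. The group $U$ acts on $V$ by the isometries $(R_h\varphi)(y):=\varphi(yh)$.

Put $\Delta_i:=R_{u_i}-1$, so that $\|\Delta_i\|\leq 1$. Every eigenvalue of $R_{u_i}$ is a product of eigenvalues of $u_i$. Since $u_i\equiv 1\pmod{\ell^2}$, the eigenvalues of $\Delta_i$ have absolute value at most $\ell^{-2}$. Thus the characteristic polynomial of $\ell^{-2}\Delta_i$ has coefficients in $\ZZ_\ell$. By the Cayley--Hamilton theorem, every power of $\ell^{-2}\Delta_i$ is a $\ZZ_\ell$-linear combination of the powers with exponent less than $m$. Hence
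\begin{equation}\label{E:decay}
\|\Delta_i^{\,j}\|\leq \ell^{2m-2j}\qquad\text{for all } j\geq 0.
\end{equation}

For non-negative integers $t_1,\dots,t_d$, the binomial theorem gives
\begin{equation}\label{E:mahler}
F(t)=(R_{u_1}^{t_1}\cdots R_{u_d}^{t_d}f)(g)=\sum_{j_1,\dots,j_d\geq 0}(\Delta_1^{j_1}\cdots\Delta_d^{j_d}f)(g)\binom{t_1}{j_1}\cdots\binom{t_d}{j_d}.
\end{equation}
Consider a term with $j_1+\cdots+j_d=J$. It is a polynomial in $t$ of degree at most $J$. By \eqref{E:decay} and the inequality $|1/j!|\leq \ell^{j}$, its coefficients have absolute value at most $\ell^{2dm-J}$. So the series \eqref{E:mahler} converges in $\QQ_\ell\langle t_1,\dots,t_d\rangle$, and by continuity it represents $F$ on all of $\ZZ_\ell^d$.

The same estimate shows that each monomial of degree greater than $2dm$ has a coefficient of absolute value less than $1$. On the other hand, $F$ takes a value of absolute value $1$ on $\ZZ_\ell^d$, so some coefficient has absolute value at least $1$. Therefore $w(F)\leq 2dm$.
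\end{proof}

The following estimate goes back to Oesterl\'e \cite{Oes}. We include the short proof.

\begin{lemma}\label{L:oesterle}
Let $F\in\QQ_\ell\langle t_1,\dots,t_d\rangle$ be non-zero. The zeros of $F$ in $\ZZ_\ell^d$ lie in at most $w(F)\,\ell^{k(d-1)}$ classes modulo $\ell^k$.
\end{lemma}

\begin{proof}
We argue by induction on $k$. If $w(F)=0$, then $F$ has no zeros. This settles the case $k=0$.

Let $k\geq 1$. Scale $F$ so that it has coefficients in $\ZZ_\ell$ and non-zero reduction $\overline F$. For $a\in\{0,\dots,\ell-1\}^d$, let $\mu_a$ be the order of vanishing of $\overline F$ at $a$, and put $F_a(t):=F(a+\ell t)$. Some coefficient of $F_a$ of degree $\mu_a$ has absolute value $\ell^{-\mu_a}$, while all coefficients of higher degree are smaller. Thus $w(F_a)\leq\mu_a$.

By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the orders of vanishing of a non-zero polynomial of degree $D$ at the points of $\FF_\ell^d$ sum to at most $D\ell^{d-1}$. So $\sum_a\mu_a\leq w(F)\ell^{d-1}$. By induction, the number of classes to be counted is at most
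\[
\sum_a w(F_a)\,\ell^{(k-1)(d-1)}\leq w(F)\,\ell^{k(d-1)}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{P:key}}

Take the groups $U_k$ from Lemma~\ref{L:uniform}, so that $U_0=U$. Part (i) holds by construction.

The map $f\mapsto f\circ u$ embeds the ring of polynomial functions on $U$ in the domain $\QQ_\ell\langle t_1,\dots,t_d\rangle$. Hence the Zariski closure of $U$ is irreducible. It is also a subgroup of finite index in $G$, so it equals $G^\circ$. In particular, $U\subseteq\Gamma^\circ$, and $gU$ is Zariski dense in $gG^\circ$.

Let $Z$ and $g$ be as in (ii). One of the polynomials $f$ defining $Z$ is not identically zero on $g\Gamma^\circ$, and hence is not identically zero on $gU$. Part (ii) follows by applying Lemmas~\ref{L:degree} and~\ref{L:oesterle} to $F(t)=f(g\,u(t))$.

For (iii), we use the parametrization theorem of Cluckers, Comte and Loeser \cite[Theorem~3.1.3]{CCL}, in the case of order one. It says that for a subanalytic family of subsets of $\ZZ_\ell^d$ of dimension $s$, there is a number $B$ such that every member is the union of the images of at most $B$ maps that are defined on subsets of $\ZZ_\ell^s$ and are $1$-Lipschitz. Each member then meets at most $B\ell^{ks}$ classes modulo $\ell^k$.

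The set $Z$ can be defined by $m$ polynomials $f_1,\dots,f_m$ of degree at most $e$ with coefficients in $\ZZ_\ell$. Write $u_i=1+\ell^2v_i$. In the coordinates $t$, the set $Z\cap gU$ is
\[
\big\{t\in\ZZ_\ell^d:\ f_j\big(g(1+\ell^2v_1)^{t_1}\cdots(1+\ell^2v_d)^{t_d}\big)=0\ \text{ for } 1\leq j\leq m\big\}.
\]
Regard the entries of $g,v_1,\dots,v_d$ and the coefficients of the $f_j$ as parameters ranging over $\ZZ_\ell$. Since $\ell^{2j}/j!\to 0$, the equations are power series in $t$ and the parameters whose coefficients tend to $0$. They thus define a subanalytic family that depends only on $n$, $\ell$, $e$ and $d\leq n^2$. The parameters for which the fiber has a given dimension form a subanalytic set. Since $Z\cap gU\subseteq Z'$, part (iii) follows by applying the theorem for each $s\leq\dim Z'$. \qed

\section{Proof of Theorems~\ref{T:count} and~\ref{T:least}}\label{S:main}

Conjugating $\rho$ does not change the degree of an algebraic condition, so we may assume that $\Gamma\subseteq\GL_n(\ZZ_\ell)$. Take $U_k$ as in Proposition~\ref{P:key}, and let $L_k$ be the fixed field of $\rho^{-1}(U_k)$. Then $\Gal(L_k/K)=\Gamma/U_k$, and $L_k/\QQ$ is unramified away from $N$.

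Throughout this section, implied constants may depend on $n$, $\ell$ and $[K:\QQ]$. Proposition~\ref{P:key}(i) and Lemma~\ref{L:disc} give
\begin{equation}\label{E:disc}
n_{L_k}\ll\ell^{kd}\qquad\text{and}\qquad \log\big(2D_{L_k}n_{L_k}^{n_{L_k}}\big)\ll\ell^{kd}(\log N+k).
\end{equation}

\subsection{Proof of Theorem~\ref{T:count}}

We first bound $\pi_{Z'}(x)$. We may assume that $Z'$ is non-empty, so that $d\geq 1$. The image $C_k$ of $Z'$ in $\Gamma/U_k$ is stable under conjugation, and $\pi_{Z'}(x)\leq\pi_{C_k}(x,L_k/K)$. By Proposition~\ref{P:key}(iii),
\begin{equation}\label{E:density}
|C_k|/[\Gamma:U_k]\leq A\,(\ell^{kd})^{-\beta}
\end{equation}
for some $A\geq 1$ depending only on $n$, $\ell$ and $e$. When $\beta\leq 1/d$, Proposition~\ref{P:key}(ii) lets us take $A=2dm\ll e^{n^2}$.

To prove (a), let $c_3\geq 2$ be a large constant. If $E(x)>1/c_3$, the claim follows from the trivial bound $\pi_{Z'}(x)\ll x/\log x$. Otherwise, let $k\geq 0$ be the largest integer with $\ell^{kd}\leq 1/(c_3E(x))$. Then $\ell^{kd}\leq\log x$, so $k\ll\log\log x$ and
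\[
\ell^{kd}(\log N+k)\ll c_3^{-1}\log x.
\]
By \eqref{E:disc}, we can choose $c_3$ in terms of $n$, $\ell$ and $[K:\QQ]$ so that Theorem~\ref{T:finite count}(i) applies to $L_k/K$. The maximality of $k$ gives $\ell^{kd}\gg 1/E(x)$. With \eqref{E:density}, we obtain $\pi_{Z'}(x)\ll A\,E(x)^\beta x/\log x$.

Now assume GRH. Both claims of (b) are trivial if $E_{\mathrm{GRH}}(x)>1$, so assume that $E_{\mathrm{GRH}}(x)\leq 1$. Let $k\geq 0$ be the largest integer with $\ell^{kd}\leq 1/E_{\mathrm{GRH}}(x)$. Then $k\ll\log x$, and \eqref{E:disc} gives
\[
x^{1/2}(\log D_{L_k}+n_{L_k}\log x)\ll x^{1/2}\ell^{kd}\log(Nx)\leq x/\log x.
\]
Theorem~\ref{T:finite count}(ii) and \eqref{E:density} now give $\pi_{Z'}(x)\ll A\,E_{\mathrm{GRH}}(x)^\beta x/\log x$.

Finally, whether or not $Z'$ is empty, the set $Z-Z'$ is a union of cosets of $U_0$ of total density $\delta(Z)$. Apply Theorem~\ref{T:finite count}(ii) to $L_0/K$ and discard the $O(\log N)$ primes dividing $N$. We find that
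\[
\pi_{Z-Z'}(x)=\delta(Z)\Li(x)+O\big(x^{1/2}\log(Nx)\big).
\]
The error term equals $O(E_{\mathrm{GRH}}(x)\,x/\log x)$. It is acceptable because $E_{\mathrm{GRH}}(x)\leq 1$ and $\beta\leq 1$. \qed

\subsection{Proof of Theorem~\ref{T:least}}

Take $g\in\Omega$, and let $k\geq 0$ be the smallest integer with $\ell^k>2dm$. By Proposition~\ref{P:key}(ii), the set $Z$ meets fewer than $\ell^{kd}$ cosets of $U_k$ in $gU_0$. So there is a $\sigma\in\Gal_K$ with
\[
\rho(\sigma)U_k\subseteq\Omega-Z.
\]
Since $m\ll e^{n^2}$ and $d\leq n^2$, we have $[L_k:K]\ll e^{n^4}$.

Let $M$ be the Galois closure over $\QQ$ of $L_k(\sqrt{N},\sqrt{-1})$. The primes that ramify in $M$ are exactly those dividing $2N$, and
\[
n_M\leq 4\,[K:\QQ]!\,[L_k:K]^{[K:\QQ]}.
\]
By Lemma~\ref{L:disc}, we have $\log D_M\ll e^{\kappa_0}\log N$ with $\kappa_0:=n^4[K:\QQ]+1$.

Let $p$ be the prime that Theorem~\ref{T:finite least} attaches to $\sigma|_M$. It does not divide $N$, and it satisfies the required bounds with $\kappa=2\kappa_0$. Choose a prime $\mathfrak P$ of $M$ above $p$ whose Frobenius element is $\sigma|_M$. Because $\sigma$ fixes $K$, the prime $\p$ of $K$ below $\mathfrak P$ has degree one, and the Frobenius of $\mathfrak P$ over $K$ is again $\sigma|_M$. Hence $\rho(\Frob_\p)$ meets $\rho(\sigma)U_k$. \qed

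\section{Proof of Theorem~\ref{T:ordinary}}\label{S:ordinary}

Let $\rho$ be the dual of $H^2(X_{\Kbar},\QQ_2(1))$. Its dimension $n$ is $6$ or $22$. The group $\Gamma$ preserves the intersection form and fixes an ample class, so it lies in an orthogonal group in $n-1$ variables. Thus $d\leq 10$ for an abelian surface and $d\leq 210$ for a K3 surface. Let $Z\subseteq\Gamma$ be the zero set of
\begin{equation}\label{E:ford}
f_{\mathrm{ord}}(g):=\prod_{j=-n}^{n}(\tr g-j).
\end{equation}
It is an algebraic condition of degree $2n+1$.

\begin{lemma}\label{L:ordinary}
Let $\p\nmid N$ be a prime of degree one. The reduction of $X$ at $\p$ is ordinary if and only if $\rho(\Frob_\p)$ lies outside $Z$.
\end{lemma}

\begin{proof}
Put $p=\Nm\p$, and let $a\in\ZZ$ be the trace of geometric Frobenius on $H^2$. Then $\tr\rho(\Frob_\p)=a/p$, and this number lies in $[-n,n]$. So $\rho(\Frob_\p)\subseteq Z$ if and only if $p$ divides $a$.

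We have $h^{0,2}(X)=1$. Since the Newton polygon lies above the Hodge polygon \cite{Maz}, at most one Frobenius eigenvalue on $H^2$, counted with multiplicity, is a $p$-adic unit. For an abelian or K3 surface, there is such an eigenvalue exactly when the reduction is ordinary. This is therefore equivalent to $p\nmid a$.
\end{proof}

\begin{lemma}\label{L:nonconstant}
The component $\Gamma^\circ$ is not contained in $Z$.
\end{lemma}

\begin{proof}
Suppose that it is. The trace then takes finitely many values on the connected group $G^\circ$, so it is identically $n$ there. Applying this to the powers of an element, we see that every element of $\Gamma^\circ$ is unipotent. Hence, on an open subgroup of $\Gal_K$, the representation $\rho$ is a successive extension of trivial characters. Its Hodge--Tate weights at a prime above $2$ are then all zero. This contradicts the Hodge--Tate decomposition \cite{Fal88}, since $h^{0,2}(X)\neq 0$.
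\end{proof}

Part (a) now follows from Theorem~\ref{T:least} with $\Omega=\Gamma^\circ$. Part (b) follows, with $\delta_X=1-\delta(Z)>0$, from Theorem~\ref{T:count}(b) applied to $Z$ and to $\Gamma$ itself. Here we use that $K$ has only $O_{[K:\QQ]}(x^{1/2})$ primes of norm at most $x$ and degree greater than one. \qed

\section{Proof of Theorem~\ref{T:torus}}\label{S:torus}

For a tuple $\alpha=(\alpha_1,\dots,\alpha_b)$ in a multiplicative abelian group and $\nu\in\ZZ^b$, write $\alpha^\nu:=\prod_j\alpha_j^{\nu_j}$. We first bound the multiplicative relations among Frobenius eigenvalues. Finiteness statements of this kind are due to Serre \cite{SerIV}. The argument below is that of \cite[Lemma~2.5 and Proposition~2.6]{Zyw}, adapted to weight $i$.

\begin{lemma}\label{L:relations}
There is an integer $B\geq 1$, depending only on $b$ and $i$, with the following property. Let $p$ be a prime, and let $\alpha_1,\dots,\alpha_b\in\CC$ be the roots of a monic integer polynomial of degree $b$. If they all have absolute value $p^{i/2}$, then the group $R:=\{\nu\in\ZZ^b:\alpha^\nu=1\}$ is generated by vectors in $[-B,B]^b$.
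\end{lemma}

\begin{proof}
The splitting field $M$ has degree at most $b!$. Since $\alpha_j\overline{\alpha}_j=p^i$ and both factors are algebraic integers, each $\alpha_j$ is a unit away from $p$. Moreover, $0\leq v(\alpha_j)\leq i\cdot b!$ for each normalized valuation $v$ of $M$ above $p$.

Let $R'$ be the group of $\nu\in\ZZ^b$ with $\sum_j\nu_jv(\alpha_j)=0$ for all such $v$. It contains $R$, and it is the kernel of an integer matrix whose size and entries are bounded in terms of $b$ and $i$. For $\nu\in R'$, the number $\alpha^\nu$ is a unit whose conjugates all have the same absolute value. By Kronecker's theorem it is a root of unity. So $[R':R]$ is at most the number of roots of unity in $M$, which is bounded in terms of $b$. This leaves finitely many possibilities for $R$, and the lemma follows.
\end{proof}

Let $\rho$ be the dual of $H^i(X_{\Kbar},\QQ_2)$. Fix a maximal torus $T$ of $G^\circ$ over $\overline\QQ_2$, and let $\chi=(\chi_1,\dots,\chi_b)$ be its weights in this representation, listed with multiplicity. They generate the character group $X^*(T)\cong\ZZ^r$. The semisimple part of any element of $G^\circ(\overline\QQ_2)$ is conjugate in that group to some $t\in T(\overline\QQ_2)$, and the eigenvalues of the element are then the $\chi_j(t)$.

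\begin{lemma}\label{L:ftor}
There is a conjugation invariant polynomial $f_{\mathrm{tor}}$ on $b\times b$ matrices, with integer coefficients and of degree $O_{b,i}(1)$, such that the following hold.
\begin{enumerate}
\item[(i)] The polynomial $f_{\mathrm{tor}}$ does not vanish identically on $\Gamma^\circ$.
\item[(ii)] Let $\p\nmid N$ be a prime of degree one with $\rho(\Frob_\p)\subseteq\Gamma^\circ$ and $f_{\mathrm{tor}}(\rho(\Frob_\p))\neq 0$. Then evaluation at a corresponding element $t\in T(\overline\QQ_2)$ gives an isomorphism $X^*(T)\cong\Phi_\p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal B:=\ZZ^b\cap[-B,B]^b$, with $B$ as in Lemma~\ref{L:relations}. For an invertible matrix $g$ with eigenvalues $\lambda=(\lambda_1,\dots,\lambda_b)$, consider
\[
Q_g(Y):=\prod_{\nu\in\mathcal B}\Big((\det g)^B\,(Y+1-\lambda^\nu)\Big).
\]
Its coefficients are symmetric integer polynomials in the $\lambda_j$. They are thus conjugation invariant integer polynomials in the entries of $g$, of degree at most $2bB|\mathcal B|$.

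Let $a$ be the number of $\nu\in\mathcal B$ with $\chi^\nu=1$ in $X^*(T)$, and define $f_{\mathrm{tor}}(g)$ to be the coefficient of $Y^a$ in $Q_g(Y)$. For $g\in G^\circ(\overline\QQ_2)$ with corresponding element $t$, we have
\[
f_{\mathrm{tor}}(g)=(\det g)^{B|\mathcal B|}\prod_{\nu\in\mathcal B,\ \chi^\nu\neq 1}\big(1-\chi^\nu(t)\big).
\]
This is not identically zero on the irreducible variety $T$. Since $\Gamma^\circ$ is Zariski dense in $G^\circ$, we obtain (i).

Now take $\p$ as in (ii). Every $\nu\in\mathcal B$ with $\chi^\nu(t)=1$ satisfies $\chi^\nu=1$. By Lemma~\ref{L:relations}, these vectors generate all the relations among the $\chi_j(t)$. So evaluation at $t$ is injective on $X^*(T)$. Its image is the group generated by the Frobenius eigenvalues, which is isomorphic to $\Phi_\p$.
\end{proof}

Let $Z$ be the zero set of $f_{\mathrm{tor}}$ in $\Gamma$. Part (a) of Theorem~\ref{T:torus} follows from Theorem~\ref{T:least} with $\Omega=\Gamma^\circ$.

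For part (b), Lemma~\ref{L:ftor} shows that each exceptional prime of degree one has Frobenius in $Z\cap\Gamma^\circ\subseteq Z'$. Since $d\leq b^2$, we can apply Theorem~\ref{T:count} with $\beta=1/b^2$. As before, the primes of higher degree contribute $O_{[K:\QQ]}(x^{1/2})$. \qed

\section{Proof of Corollary~\ref{C:reductions}}\label{S:cor}

\subsection{K3 surfaces}

Take $i=2$ in \S\ref{S:torus}. The representation of \S\ref{S:ordinary} is then the twist $\rho(-1)$. On the image of $\rho\oplus\rho(-1)$, consider the product of $f_{\mathrm{tor}}$, evaluated on the first block, and the polynomial $f_{\mathrm{ord}}$ of \eqref{E:ford}, evaluated on the second. By Lemmas~\ref{L:nonconstant} and~\ref{L:ftor}(i), neither factor vanishes on the identity component of the Zariski closure. That component is irreducible, so the product does not vanish on it either. Theorem~\ref{T:least} therefore gives a prime $\p$ within the stated bounds that is ordinary and satisfies the conclusion of Lemma~\ref{L:ftor}(ii).

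Let $\mathfrak q\nmid N$ be any prime. Its residue characteristic is odd, so the Tate conjecture holds for the reduction at $\mathfrak q$ \cite{MP}. The geometric Picard number of the reduction is thus the number of eigenvalues $\alpha$ of $\rho(\Frob_{\mathfrak q})$ for which $\alpha/\Nm\mathfrak q$ is a root of unity.

An ample class gives a character $\chi_0$ of $G$ with $\chi_0(\rho(\Frob_{\mathfrak q}))=\Nm\mathfrak q$. Let $\eta$ be the number of indices $1\leq j\leq 22$ with $\chi_j=\chi_0|_T$. Some power of $\rho(\Frob_{\mathfrak q})$ lies in $G^\circ$, so the geometric Picard number at $\mathfrak q$ is at least $\eta$. At $\p$ it is exactly $\eta$, because evaluation at $t$ is injective on the torsion-free group $X^*(T)$. This proves (a).

\subsection{Real multiplication}

Take $i=1$ in \S\ref{S:torus}, and put $F:=\End(X_{\Kbar})\otimes\QQ$. By Faltings \cite{Fal83}, the group $G^\circ$ is reductive with commutant $F\otimes\QQ_2$. The rational Tate module is free of rank $2$ over this algebra. Over $\overline\QQ_2$, it is therefore a sum of $g$ pairwise non-isomorphic irreducible representations of $G^\circ$ of dimension $2$. The two weights of such a representation are distinct and conjugate under the Weyl group, and either one determines the representation. Hence $\chi_1,\dots,\chi_{2g}$ are distinct.

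By Theorem~\ref{T:least}, there is a prime $\p$ within the stated bounds that satisfies the conclusion of Lemma~\ref{L:ftor}(ii). For $j\neq k$, the ratio $\chi_j(t)/\chi_k(t)$ is then not a root of unity, so every power of Frobenius has distinct eigenvalues. By Tate \cite{Tat}, the geometric endomorphism algebra of the reduction is commutative of dimension $2g$, and so is a product of CM fields. The totally real field $F$ embeds in each factor, so each factor has degree at least $2g$. The algebra is thus a field, and the reduction is absolutely simple. \qed

\end{document}
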